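# Reaction-diffusion model for a sexual population structured in dispersal and space: the shape of the accelerating front

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a population whose individuals diffuse at a heritable rate, reproduce sexually according to Fisher's infinitesimal model, and compete with all individuals at the same place. Its invasion front accelerates, and the equation has no comparison principle.

We determine the shape of this front. For every nonzero, bounded, compactly supported initial datum, the total density, viewed on the scale $t^{1/4}$, converges to a travelling wave of the Fisher-KPP equation. The limit is not the wave of minimal speed. It is the explicit wave of Ablowitz and Zeppetella, of speed $5/\sqrt6$. We also prove that, at every point of the front and of its leading edge, the dispersal rates concentrate at the value conjectured by Dekens and Lavigne.

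Like Boutillon and Rossi, we freeze the nonlocal terms, discard the traits outside a window, and compare what remains with local equations.

## 1 Introduction

### 1.1 Presentation of the model

Let $f(t,x,\theta)$ be the density of a population at time $t>0$ and position $x\in\mathbb R$. The trait $\theta\in\Theta:=(\theta_{\min},+\infty)$, with $\theta_{\min}>0$, is the diffusivity of an individual. We consider the equation

$$\partial_tf=\theta\,\partial_{xx}f+B[f]-\rho f,\qquad \rho(t,x):=\int_\Theta f(t,x,\theta)\,d\theta,\qquad f(0)=f_0. \tag{1.1}$$

The birth term acts on the trait variable only:

$$B[g](\theta):=\frac1{\int_\Theta g}\iint_{\Theta^2}G\Big(\theta-\frac{\theta_1+\theta_2}2\Big)g(\theta_1)g(\theta_2)\,d\theta_1d\theta_2,\qquad B[0]:=0,$$

where $G$ is the centred Gaussian density of variance $\lambda^2>0$. This is Fisher's infinitesimal model [3]. Two parents living at the same place mate at random, and their offspring inherits the average of their traits up to a Gaussian deviation. Offspring whose trait falls below $\theta_{\min}$ are lost.

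Fast individuals reach empty territory first and mate with one another there. The traits at the edge of the range therefore keep increasing, and the invasion accelerates. Dekens and Lavigne [12] point out that the precise description of the resulting front is an open question. We address two parts of it:

1. *Does the front have an asymptotic shape, and which one?*
2. *Which traits are found at a given point of the front?*

The answers are stated in Sections 2.3 and 2.4.

### 1.2 Related models

**The Fisher-KPP equation.** The equation

$$\partial_tu=\partial_{xx}u+u(1-u) \tag{1.2}$$

has a travelling wave of speed $k+1/k$ for each $k\in(0,1]$. Compactly supported data select the minimal speed $2$. Data that decay like $e^{-kx}$, with $k<1$, select the faster waves [15]. Ablowitz and Zeppetella [1] found that one wave is explicit:

$$U(z):=\big(1+e^{z/\sqrt6}\big)^{-2},\qquad z=x-\tfrac5{\sqrt6}\,t,\qquad k=\sqrt{2/3}. \tag{1.3}$$

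We shall also use the hair-trigger effect [2]: a solution of (1.2) with a nonzero datum $0\le u_0\le1$ converges to $1$ locally uniformly.

**Competition between all traits.** A term $-\rho f$ destroys the comparison principle. Boutillon and Rossi [8] obtain a persistence criterion in spite of it, for an asexual population with unbounded traits. They treat $\rho$ as a given coefficient, bound it by integrating in the trait, and return to pointwise bounds by parabolic smoothing. They then show that traits outside a bounded window cannot sustain the competition, which allows comparison with a local equation. Sections 3 and 7 contain similar steps. For bounded dispersal rates, Bouin, Henderson and Ryzhik [6] had compared a nonlocal model with two local ones by means of a Harnack inequality.

**Evolving dispersal in asexual populations.** Replacing $B[f]$ by $f+\partial_{\theta\theta}f$ gives the cane toads equation. Spreading of order $t^{3/2}$ was predicted in [5] and proved in several settings in [4, 7]. Calvez, Henderson, Mirrahimi and Turanova [10] identified the constant in a weak sense. They stress that their result does not exclude a front that oscillates or stretches.

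**Sexual populations.** Here the birth term is nonlinear even at low density. Raoul [14] treated a spatial model with constant diffusivity in the limit of fast reproduction. In a model without space, Calvez, Poyato and Santambrogio [11] estimate logarithmic derivatives through the law of the parents given the offspring, and we borrow that device.

For (1.1), spreading of order $t^{5/4}$ was predicted in [9]. Formal computations led Dekens and Lavigne [12, Conjecture 1] to the position $y_ct^{5/4}$ and, at and ahead of the front, to the mean trait $\bar\theta$, where

$$y_c:=4\sqrt{\lambda/3},\qquad \bar\theta(t,x):=\Big(\frac{3\lambda^2x^2}{2t}\Big)^{1/3}.$$

These computations take place on the scale $t^{5/4}$, where the front appears as a jump. To our knowledge, its profile has not been identified before.

## 2 Main results

### 2.1 Assumptions on the initial datum

Throughout, $f_0$ is nonnegative, bounded, compactly supported in $\mathbb R\times\overline\Theta$, and not almost everywhere zero. A solution is a nonnegative function $f\in C([0,+\infty);L^1(\mathbb R\times\Theta))$ that satisfies Duhamel's formula, with $\rho$ bounded on bounded time intervals.

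### 2.2 Well-posedness of the problem

**Theorem 2.1.** *Problem (1.1) has a unique solution. For $t>0$, the function $\rho$ is continuous and satisfies $0<\rho(t,x)\le C\log(2+t)$.*

### 2.3 Shape of the front

Our main result describes the front that moves to the right. The other front is obtained by reflection.

**Theorem 2.2.** *There exist $\alpha\in(1,5/4)$ and a function $X(t)=y_ct^{5/4}+o(t^\alpha)$ such that*

$$\lim_{t\to+\infty}\ \sup_{x\ge X(t)-t^\alpha}\ \left|\rho(t,x)-\Big(1+\exp\frac{x-X(t)}{\sqrt{12\lambda}\;t^{1/4}}\Big)^{-2}\right|=0 .$$

*Moreover, $X(t)-X(t-1)\sim\frac54y_ct^{1/4}$.*

In particular, for $m\in(0,1)$, the rightmost point where $\rho(t,\cdot)=m$ is

$$X(t)+\big(\sqrt{12\lambda}\,\log(m^{-1/2}-1)+o(1)\big)\,t^{1/4}.$$

The density reaches the carrying capacity behind the front, and the width of the front is smaller than its position by a factor of order $t$.

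### 2.4 Traits carried by the front

**Theorem 2.3.** *Let $\alpha<5/4$ and $y_1>y_c$. There is $c>0$ such that, uniformly for $y_ct^{5/4}-t^\alpha\le x\le y_1t^{5/4}$, as $t\to+\infty$,*

$$\int_\Theta\Big(\frac\theta{\bar\theta(t,x)}-1\Big)^2\,\frac{f(t,x,\theta)}{\rho(t,x)}\,d\theta=O(t^{-c}),\qquad \log\rho(t,x)=t-t\Big(\frac x{y_ct^{5/4}}\Big)^{4/3}+O(t^{1-c}).$$

This suggests why (1.3) appears. At the front, the diffusivity $\bar\theta$ and the slope $p$ of the main term of $-\log\rho$ satisfy $\bar\theta p^2=2/3$, whatever the value of $\lambda$. However, an error $O(t^{1-c})$ in $\log\rho$ says nothing by itself about the scale $t^{1/4}$. Section 7 bridges this gap.

The conjecture in [12] also predicts a Gaussian local distribution of the traits, and the mean trait far behind the front. We do not prove these two predictions.

### 2.5 Scheme of the proof and conventions

In [8], the window of relevant traits is supplied by an assumption on the fitness. In our problem it is created by the dynamics, and we must show that its relative width is a negative power of $t$.

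Section 4 proves that large traits occur only where the density is small. Section 5 deduces the Laplace transform of $\rho$, with a power-saving error. Section 6 localises the traits. Section 7 freezes their distribution, which restores a comparison principle, and descends from the scale $t^{5/4}$ to the scale $t^{1/4}$.

Measuring $\theta$ in units of $\sqrt2\lambda$ and $x$ in units of $(\sqrt2\lambda)^{1/2}$, we assume from now on that $\lambda^2=1/2$, that is,

$$G(\xi)=\pi^{-1/2}e^{-\xi^2}.$$

We use the following conventions.

- The letter $T$ denotes a large time.
- We write $O_-(T)$ for a quantity that is $O(T^{1-c})$ for some $c>0$.
- A quantity is *negligible* if it is $O(e^{-KT})$ for every $K$.
- The heat kernel is $\Gamma_\tau(x):=(4\pi\tau)^{-1/2}e^{-x^2/4\tau}$, and $*$ is convolution in $x$.
- The constants $c,C>0$ may change from line to line. Auxiliary letters are local to each section.

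## 3 Well-posedness of the model (Theorem 2.1)

*Proof of Theorem 2.1.*

**Step 1. Existence and uniqueness.** On nonnegative functions, $B$ is $3$-Lipschitz in $L^1(\Theta)$, and $\int B[g]\le\int g$. Replace $\rho$ in the equation by a given coefficient $0\le V\le A$ on $[0,T]\times\mathbb R$. The iteration $f^0=0$,

$$f^{j+1}(t)=e^{-At}\,\Gamma_{\theta t}*f_0+\int_0^te^{-A(t-s)}\,\Gamma_{\theta(t-s)}*\big((A-V)f^j+B[f^j]\big)(s)\,ds, \tag{3.1}$$

converges in $C([0,T];L^1)$ to the unique solution $f_V\ge0$, and $\|f_V(t)\|_1\le e^t\|f_0\|_1$.

Since $\Gamma_{\theta\tau}\le C\tau^{-1/2}$, the densities $\int f^jd\theta$ converge uniformly to $\rho_V:=\int f_Vd\theta$. Duhamel's formula also gives $\rho_V\le Ce^t$, with $C$ independent of $V$, and

$$\|\rho_V(t)-\rho_{V'}(t)\|_\infty\le C_{T,A}\int_0^t(t-s)^{-1/2}\|V(s)-V'(s)\|_\infty\,ds.$$

Thus an iterate of $V\mapsto\rho_V$ is a contraction on $\{0\le V\le Ce^T\}$. Its fixed point gives the solution. Continuity and positivity of $\rho$ follow from Duhamel's formula.

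**Step 2. Exponential moments.** By the Cauchy-Schwarz inequality, $\int e^{r\theta}B[g]\le e^{r^2/4}\int e^{r\theta}g$. Fix $t$, $p\in\mathbb R$ and $r\ge0$, and integrate (3.1) at times $s\le t$ against $e^{px+(r+p^2(t-s))\theta}$. Induction on $j$ and Fatou's lemma give

$$\iint e^{px+r\theta}f(t)\le\exp\big(te^{(r+p^2t)^2/4}\big)\iint e^{px+(r+p^2t)\theta}f_0. \tag{3.2}$$

This justifies the moment computations below. Taking $p=0$ and $r=1$, we see that for $t\le T$ the integral of $\theta^2(f+B[f])$ over $\{\theta\ge T^{11/10}\}$ is negligible.

**Step 3. Logarithmic bound.** Let $\psi(x,\theta):=\sqrt\theta/(\theta+x^2)$. Then $\theta|\psi_{xx}|\le C\psi$ and $\theta|\psi_\theta|\le\psi/2$. If an offspring with deviation $\xi$ survives, its trait and the larger parental trait differ by a factor at most $C(1+|\xi|)$. Hence $\int\psi B[f]\,d\theta\le C\int\psi f\,d\theta$.

For any $x_0$, the function $J(t):=\iint\psi(x-x_0,\theta)f$ therefore satisfies, on $[0,T]$,

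$$J'\le\iint(C_0-\rho)\psi f\le-J+(C_0+1)\iint_{\{\rho\le C_0+1\}}\psi f\le-J+C\log T.$$

The last inequality uses Step 2 and $\int\sup_{\theta_{\min}<\theta<T^2}\psi\,dx\le C\log T$. So $J\le C\log T$. For $t\ge1$ we have

$$f(t)\le\Gamma_\theta*f(t-1)+\int_0^1\Gamma_{\theta\tau}*B[f(t-\tau)]\,d\tau. \tag{3.3}$$

Since $\Gamma_{\theta\tau}\le C\tau^{-1/2}\psi$ for $\tau\le1$, we obtain $\rho(t,x_0)\le C\log T$. ∎

From now on $A:=C\log T$, with $C$ so large that $\rho\le A/4$ on $[0,T]\times\mathbb R$.

For $\tau\le1$ we also have $\Gamma_{\theta\tau}(x-x')\le C\tau^{-1/2}e^{p(x'-x)+p^2\theta}$. Thus (3.3) and Step 2 give, for $\Sigma\subset\Theta$ and $0\le p\le CT^{-1/4}$,

$$\int_\Sigma\theta^2f(T,x,\theta)\,d\theta\le e^{T^{2/3}-px}\sup_{T-1\le t\le T}\iint_{\mathbb R\times\Sigma}e^{px'}(f+B[f])(t)\ +\ \text{negligible}. \tag{3.4}$$

## 4 An energy estimate for large traits

For $r\ge1$, set

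$$b_r(t,x):=\frac1r\log\Big(\frac1\rho\int_\Theta e^{r\theta}f\,d\theta\Big).$$

By Jensen's inequality, $b_r$ is at least the local mean trait.

**Proposition 4.1.** *There is $c>0$ such that, for large $T$, $0<t\le T$ and $r\ge1$,*

$$\int_{\mathbb R}\rho\,\exp\Big(\frac{1-T^{-c}}2(b_r-3r)_+^2\Big)\frac{dx}{1+|x|}\le\exp\big(t+3r^2+T^{1-c}\big).$$

We construct an energy that diffusion does not increase and that $B$ almost does not increase. Let $\delta>0$ be small, $\gamma:=1-\delta$ and $R^2:=50\log(1/\delta)$. Take a smooth odd function $\iota$ with $\iota(u)=u$ on $[0,R]$, constant on $[R+1,\infty)$, and satisfying $0\le\iota'\le1$ and $|\iota''|\le C$. Set

$$2\kappa(u):=(\gamma+\tfrac12)\,\iota(u)^2,\qquad\omega(u):=(\gamma+\tfrac12)u^2-2\kappa(u)\ge0.$$

Then $0\le\kappa\le CR^2$ and $|\kappa'|+|\kappa''|\le CR$. If $u$ is Gaussian with mean $\eta/2$ and variance $3/4$, then

$$\mathbb E\,\omega(u)\le\omega(\eta)+\delta. \tag{4.1}$$

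Indeed, for $|\eta|\le3R/2$ the left side is at most $2\,\mathbb E[u^2\mathbf 1_{|u|>R}]\le\delta$. For larger $|\eta|$ we have $\mathbb Eu^2\le\eta^2-(R+1)^2$.

Choose $\theta_0$ such that $f_0=0$ for $\theta\ge\theta_0$. Call $g\ge0$ *admissible* if $e^{r\theta}g\in L^1(\Theta)$ and $e^{r\theta}g'\in L^1(\theta_0,\infty)$ for all $r$, where $g'$ is the weak derivative in $\theta$. For functions of $(x,\theta)$, we require integrability in $x$ as well. The iterates (3.1) are admissible, because $\|\partial_\theta\Gamma_{\theta\tau}\|_1\le1/\theta$.

With $s:=(\theta-\theta_0)_+$ and $\chi:=\mathbf 1_{\theta\ge\delta^{-2}}$, define

$$h[g]:=\frac{s^2}2+s\,\frac{g'}g,\qquad n[g]:=g\,\exp\Big(\gamma h[g]+\chi\,\kappa\big(g'/g\big)\Big).$$

We set $n[g]=g$ for $\theta\le\theta_0$, and $n[g]=0$ where $g=0$. Since $(\gamma s+\chi\kappa')^2+\chi\kappa''\ge0$, the quantity $n[g]$ is a convex, $1$-homogeneous function of $(g,g')$. In particular it is subadditive.

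**Lemma 4.2.** *If $g(x,\theta)$ is admissible and $\tau>0$, then $\int n[\Gamma_{\theta\tau}*g]^2dx\le\int n[g]^2dx$ for almost every $\theta$.*

*Proof.* Only $\theta>\theta_0$ needs an argument. Let $u_0,v_0$ be the values of $g,g'$ at this trait. The function $u=\Gamma_{\theta\tau}*u_0$ has trait derivative $v=\Gamma_{\theta\tau}*v_0+\tau u_{xx}$.

Restrict $(u_0,v_0)$ to $\{|x|\le j,\ |v_0|\le ju_0\}$, and then convolve both functions with $\Gamma_{1/j}$. By convexity, neither operation increases the energy. By Fatou's lemma as $j\to\infty$, it suffices to treat the resulting data. For these data, with $\sigma=1/j+\theta\tau$,

$$\log n=-\frac{x^2}{4\sigma}\Big(1-\frac{\gamma s\tau}\sigma\Big)+O(1+|x|).$$

So $n$ has Gaussian decay. The derivatives of $\log u$ and of $z:=v/u$ grow at most polynomially, so we may integrate by parts.

Put $\ell:=u_x/u$, $b:=\gamma s+\chi\kappa'(z)$ and $y:=bz_x$. Then

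$$(\log n)_x=\ell+y,\qquad(\log n)_\tau=(\theta+b)(\ell_x+\ell^2)+\theta b(z_{xx}+2\ell z_x).$$

Integrating by parts the terms in $\ell_x$ and $z_{xx}$, we find

$$\frac12\frac d{d\tau}\int n^2=-\int n^2\Big[(\theta+b)(\ell+y)^2+(\theta-b)y^2+\chi\kappa''(z)\big(\ell z_x+\theta z_x^2\big)\Big].$$

If $\chi=0$, then $0\le b\le\theta$ and the bracket is nonnegative. If $\chi=1$, then $\theta/2\le b\le\theta-1$. The last term is then at most $CR\delta^2(|\ell y|+y^2)$ in absolute value, and the first two terms absorb it. ∎

**Lemma 4.3.** *There is $C$, independent of $\delta$, such that every admissible $g(\theta)$ satisfies*

$$\|n[B[g]]\|_{L^2(\Theta)}\le(1+C\delta)\,\|n[g]\|_{L^2(\Theta)}+\exp(\delta^{-C})\int_\Theta g.$$

*Proof.* We may assume $\int g=1$. Fix $\theta$ and write $B=B[g](\theta)$. Set

$$\xi:=\theta-\frac{\theta_1+\theta_2}2,\qquad d:=\frac{\theta_1-\theta_2}2.$$

The parents of an offspring of trait $\theta$ have the symmetric probability density $\pi:=G(\xi)g(\theta_1)g(\theta_2)/B$. We write $\langle\cdot\rangle$ for averages under $\pi$. Then $B'/B=-\eta$, where $\eta:=2\langle\xi\rangle$.

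Jensen's inequality gives $Be^{-\gamma s\eta}\le\sup_\xi G(\xi)e^{2s|\xi|}\le e^{s^2}$. For any fixed $K$, the range $\theta\le\delta^{-K}$ therefore contributes at most $\exp(\delta^{-C})$.

Now let $\theta>\delta^{-K}$, with $K$ a large constant. Define

$$v:=\gamma\big(h[g](\theta_1)-h[B](\theta)\big),\qquad D:=\log\frac{g(\theta_1)}B+2v+2\big(\chi\kappa(g'/g)\big)(\theta_1)-2\kappa(\eta).$$

We claim that $\langle e^D\rangle\ge e^{-C\delta}$. This can be rewritten as

$$n[B](\theta)^2\le e^{C\delta}\iint G(\xi)\,n[g](\theta_1)^2g(\theta_2)\,d\theta_1d\theta_2,$$

and integration in $\theta$ then proves the lemma. To prove the claim, we may assume $\langle e^D\rangle\le1$.

**Step 1. Moments of the law of the parents.** Let $s_1:=\theta_1-\theta_0=s-\xi+d$. Since $\partial_{\theta_1}G(\xi)=\xi G(\xi)$, integration by parts gives

$$\langle h[g](\theta_1)\rangle=\big\langle(s_1^2/2-1-s_1\xi)\mathbf 1_{s_1>0}\big\rangle.$$

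On $\{s_1\le0\}$, the variable $s_1$ is bounded and $|\xi|+|d|\ge s$. Removing the indicator and using $h[B]=s^2/2-s\eta$, we get

$$\frac{\langle v\rangle}\gamma=\frac12\langle3\xi^2+d^2\rangle-1+O\Big(\frac{\langle\xi^2+d^2\rangle}s\Big). \tag{4.2}$$

The marginal $\pi_1$ of $\theta_1$ satisfies $\pi_1\le g/B$. So $\langle e^D\rangle\le1$ implies $\|\pi_1e^v\|_2\le e^M$, where $M:=\max\kappa$.

Let $w:=\theta_1-\theta=d-\xi$. We have $v_+\le M+|w|+e^{v-M-|w|}$. The Cauchy-Schwarz inequality yields $\langle v_+\rangle\le M+\langle|w|\rangle+1$. Together with (4.2), this gives

$$\langle\xi^2+d^2+|v|\rangle\le CR^2,\qquad|\eta|\le CR. \tag{4.3}$$

**Step 2. The law of the parents is almost Gaussian.** Let $u_i:=\theta_i-\theta+\eta$, and let $\varphi$ be the standard Gaussian density. Then

$$\pi^\eta:=G(\xi)\varphi(u_1)\varphi(u_2)/\varphi(\eta)$$

is a Gaussian probability density on $\mathbb R^2$. Under it, $\xi$ and $d$ are independent, with laws $\mathcal N(\eta/2,1/4)$ and $\mathcal N(0,1/2)$. Hence $u_1=\eta-\xi+d$ has law $\mathcal N(\eta/2,3/4)$.

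The ratio $Q:=\pi/\pi^\eta$ satisfies $\partial_1\log Q=(g'/g)(\theta_1)+u_1$. For $s_1>0$, the definition of $v$ gives

$$s_1\big((g'/g)(\theta_1)+u_1\big)=w^2/2+w\eta+v/\gamma. \tag{4.4}$$

Let $0\le\zeta\le1$ be a cutoff equal to $1$ when both $|\theta_i-\theta|\le s/4$, supported where both $|\theta_i-\theta|\le s/2$, and with $|\nabla\zeta|\le C/s$. By (4.3) and (4.4),

$$\int|\nabla(\zeta Q)|\,d\pi^\eta+\langle1-\zeta\rangle\le CR^2/s.$$

We use the Gaussian $L^1$ Poincaré inequality [13]: if $\mu$ is Gaussian with covariance at most the identity, then $\int|F-\int Fd\mu|\,d\mu\le2\int|\nabla F|\,d\mu$. It gives

$$\|\pi-\pi^\eta\|_{L^1}\le CR^2/s. \tag{4.5}$$

On $\{|u_1|,|u_2|\le R\}$ we have $\varphi(u_1)\varphi(u_2)\le e^{CR^2}\pi^\eta$, and $e^{CR^2}$ is a fixed power of $1/\delta$. For $K$ large, it follows that

$$\frac{\varphi(\eta)}B=\iint Q\,\varphi(u_1)\varphi(u_2)\ge1-\delta. \tag{4.6}$$

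**Step 3. Conclusion.** We have $\langle\log Q\rangle\ge0$ and $\langle u_1^2\rangle=\langle\xi^2+d^2\rangle$. With (4.6), these give

$$\Big\langle\log\frac{g(\theta_1)}B\Big\rangle\ge\frac{\eta^2-\langle\xi^2+d^2\rangle}2-\delta.$$

Using also (4.2)–(4.4) and the evenness of $\kappa$, we obtain

$$\langle D\rangle\ge\frac{\eta^2}2+\Big\langle(3\gamma-\tfrac12)\xi^2+(\gamma-\tfrac12)d^2+2\kappa(u_1)\Big\rangle-2\gamma-2\kappa(\eta)-C\delta.$$

The function inside the brackets is nonnegative. Truncate it at $\delta^{-2}$ and use (4.5). This bounds its average from below by its average under $\pi^\eta$, minus $C\delta$. Computing the Gaussian moments and using (4.1), we find

$$\langle D\rangle\ge\omega(\eta)-\int\omega(u_1)\,d\pi^\eta-C\delta\ge-C\delta.$$

Jensen's inequality proves the claim. ∎

*Proof of Proposition 4.1.* Consider (3.1) with $V=\rho$. Let $N_j(t):=\|n[f^j(t)]\|_{L^2(\mathbb R\times\Theta)}$ and $\rho^j:=\int f^jd\theta$. The factor $A-\rho$ lies in $[0,A]$ and does not depend on $\theta$. Subadditivity and the two lemmas give

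$$N_{j+1}(t)\le e^{-At}\|f_0\|_2+\int_0^te^{-A(t-s)}\Big((A+1+C\delta)N_j(s)+e^{\delta^{-C}}\|\rho^j(s)\|_2\Big)ds.$$

Since $\|\rho^j(s)\|_2\to\|\rho(s)\|_2\le Ce^s$ uniformly on $[0,T]$, the $N_j$ are uniformly bounded there. Grönwall's lemma then yields

$$\limsup_jN_j(t)\le\exp\big((1+C\delta)t+\delta^{-C}\big).$$

For admissible $g\ne0$, let $\langle\cdot\rangle_r$ be the average under the density proportional to $e^{r\theta}g$. Integration by parts gives $\langle h[g]\rangle_r\ge\langle s^2/2-rs-1\rangle_r$. The Cauchy-Schwarz and Jensen inequalities then imply

$$C\|n[g]\|_2\ge\int\frac{n[g]}\theta\ge e^{\langle\gamma h[g]-r\theta-\log\theta\rangle_r}\int g\ge\exp\Big(\frac{1-2\delta}2\big(\langle\theta\rangle_r-3r\big)_+^2-3r^2-\frac C\delta\Big)\int g.$$

By convexity, $\langle\theta\rangle_r\ge r^{-1}\log(\int e^{r\theta}g/\int g)$. Apply this to $g=f^j(t,x,\cdot)$, integrate against $(1+|x|)^{-1}\in L^2(\mathbb R)$, and use Fatou's lemma. Taking for $\delta$ a small negative power of $T$ ends the proof. ∎

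## 5 The Laplace transform of the density

Define

$$Z(t,p):=\int_{\mathbb R}e^{px}\rho(t,x)\,dx,\qquad\Lambda(P):=1+\tfrac32P^4,\qquad P_c:=(2/9)^{1/4}.$$

Then $y_c=\Lambda'(P_c)=\Lambda(P_c)/P_c$. For $y>0$, the minimum of $\Lambda(P)-Py$ is $1-(y/y_c)^{4/3}$.

**Proposition 5.1.** *Locally uniformly in $P>0$,*

$$\log Z(T,PT^{-1/4})\le T\Lambda(P)+O_-(T).$$

*The reverse inequality holds uniformly for bounded $P\ge P_c$.*

By (3.4), the upper bound implies, locally uniformly in $P>0$ and for all $x$,

$$\rho(T,x)\le\exp\big(T\Lambda(P)-PT^{-1/4}x+O_-(T)\big)+\text{negligible}. \tag{5.1}$$

*Proof.* We follow $Z$ along a curve. Set

$$p=p(t):=PT^{1/12}t^{-1/3},\qquad L(t):=\log Z(t,p(t))-t,\qquad Y:=\theta-\frac x{3pt}.$$

These choices give $p^2\theta+p'x=p^2Y$ and $Y_t+2p\theta Y_x=-2Y/(3t)$.

Draw $(x,\theta)$ with density $e^{px}f/Z$, then a mate $\tilde\theta$ with density $f(t,x,\cdot)/\rho$, and an independent $\xi$ with density $G$. We denote the resulting probability and expectation by $\mathbb P$ and $\mathbb E$. The offspring has trait $\hat\theta:=(\theta+\tilde\theta)/2+\xi$, and it is lost on the event $\mathcal L:=\{\hat\theta\le\theta_{\min}\}$. A hat on a function means that it is evaluated at $\hat\theta$.

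Equation (1.1) gives

$$L'=p^2\,\mathbb EY-\mathbb E\rho-\mathbb P(\mathcal L), \tag{5.2}$$

and, for test functions $\psi$ of polynomial growth,

$$\frac d{dt}\mathbb E\psi=\mathbb E\big[\psi_t+2p\theta\psi_x+\theta\psi_{xx}\big]+\operatorname{Cov}(p^2Y-\rho,\psi)+\mathbb E\big[(\hat\psi-\mathbb E\psi)\mathbf 1_{\mathcal L^c}\big]. \tag{5.3}$$

**Step 1. Upper bound.** Let $t_0:=T^{-1/2}$. By (3.2), $L(t_0)\le CT^{1/4}$. Proposition 4.1 with $r=1$ and Jensen's inequality give

$$L+\frac{1-T^{-c}}2(\mathbb E\theta-3)_+^2\le p\,\mathbb Ex+\log(1+\mathbb E|x|)+O_-(T).$$

Suppose that $L(t)\ge0$. Then $p\,\mathbb Ex_-\le Z^{-1}\int\rho\le C$. Also, $\log(1+\mathbb E|x|)\le T^{-c}p\,\mathbb E|x|+C\log T$. Hence, with $\eta$ a sufficiently small negative power of $T$,

$$p\,\mathbb Ex\ge(1-\eta)\big(L+\tfrac12(\mathbb E\theta)^2\big)-\eta T.$$

Insert this into $p^2\mathbb EY=p^2\mathbb E\theta-p\,\mathbb Ex/(3t)$ and maximise over $\mathbb E\theta$. Whenever $L\ge0$, we get

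$$L'\le p^2\,\mathbb EY\le\frac{3tp^4}{2(1-\eta)}-\frac{1-\eta}{3t}L+\frac{\eta T}t. \tag{5.4}$$

Since $(t^2p^4)'=\frac23tp^4$, the function $\frac32(1+C\eta)t^2p^4+\eta T(1+\log(t/t_0))$ is a positive supersolution. Therefore

$$L(t)\le\tfrac32t^2p^4+O_-(T)\qquad\text{on }[t_0,T]. \tag{5.5}$$

This proves the upper bound, and with it (5.1).

**Step 2. Starting the lower bound.** Let $\varepsilon:=T^{-c_1}$ with $c_1>0$ small, and assume $P\ge P_c+\varepsilon$. The competition will be harmless as long as

$$\log Z(t,p)\ge p\,y_ct^{5/4}+\varepsilon^5T. \tag{5.6}$$

This condition implies $L\ge0$, because $P_cy_c=4/3$.

At times in $[1,2]$, we have $B[f]\ge ce^{-\theta^2}$ for $|x|\le1$ and $\theta\ge\theta_0$. Keep only those offspring with $\theta-p^2t/2\in[0,1]$, and bound their death rate by $A$. This gives

$$L(t)\ge\tfrac14t^2p^4-C(At+p^2t+p^4t+p)\ge\tfrac15t^2p^4\qquad\text{for }\varepsilon^6T\le t\le\varepsilon T.$$

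For $t=\sigma T$ we have $t^2p^4=P^4\sigma^{2/3}T$ and $pt^{5/4}=P\sigma^{11/12}T$. Thus (5.6) holds strictly on this interval.

By (5.5), we also have $L(27\varepsilon^6T)-L(\varepsilon^6T)\ge c\varepsilon^4T$. So (5.2) provides a time $t_1\in[\varepsilon^6T,27\varepsilon^6T]$ at which $\bar Y:=\mathbb EY\ge c\varepsilon^2\sqrt T$.

Let $[t_1,t_2]\subset[t_1,T]$ be the largest interval on which (5.6) holds and $\bar Y\ge\varepsilon^7\sqrt T$. We work on this interval. The letter $K$ stands for quantities bounded by a fixed power of $1/\varepsilon$, so that $K\le T^{1/10}$ if $c_1$ is small.

**Step 3. Lower bound for the variance.** By (5.6), the event $\{x\le y_ct^{5/4}+\varepsilon^5T/(2p)\}$ has probability at most $Ap^{-1}e^{-\varepsilon^5T/2}$. Outside it, (5.1) at time $t$ with $P=P_c$ gives $\rho\le e^{-c\varepsilon^6T}$. Consequently

$$\mathbb E\rho^2+\mathbb P(x<0)\le e^{-\sqrt T}.$$

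Let $D:=Y-\bar Y$ and $V:=\mathbb ED^2$. Then $\mathbb E\hat D=0$ and $\mathbb E\hat D^2\le V+1$. On $\mathcal L\cap\{x\ge0\}$ we have $\hat D\le\theta_{\min}-\bar Y\le-\varepsilon^7\sqrt T/2$. It follows that

$$\mathbb P(\mathcal L)\le\frac{K(1+V)}T,\qquad\mathbb E\big[|\hat D|\mathbf 1_{\mathcal L}\big]\le\frac{K(1+V)}{\sqrt T},\qquad\mathbb E\big[\hat D\mathbf 1_{\mathcal L}\big]\le e^{-\sqrt T/2}(1+V). \tag{5.7}$$

Taking $\psi=Y$ in (5.3) gives

$$\bar Y'=-\frac2{3t}\bar Y+p^2V-\mathbb E[\rho D]-\mathbb E[\hat D\mathbf 1_{\mathcal L}]. \tag{5.8}$$

Set $S(t):=\int_{t_1}^tV$. Since $t^{2/3}p^2$ is constant, integration yields

$$\bar Y(t)\ge(t_1/t)^{2/3}\,\bar Y(t_1)+p^2\big((1-\varepsilon^4)S(t)-1\big). \tag{5.9}$$

Next, take a smooth even function $H$ with $H(u)=u^2$ for $|u|\le\varepsilon^{-2}$, $0\le H''\le2$ and $|H'|\le C\varepsilon^{-2}$. Apply (5.3) to $\psi=H(D)$. The term $\theta\psi_{xx}$ is nonnegative, and $p^2\le K/\sqrt T$. Using (5.7) and (5.8), we get

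$$\frac d{dt}\mathbb EH(D)\ge\mathbb EH(\hat D)-\mathbb EH(D)-\frac{K(1+V)}{\sqrt T}.$$

Since $H''\le2$, averaging the two parents lowers $\mathbb EH$ by at most $\mathbb E(\theta-\tilde\theta)^2/4$. This equals half the expected conditional variance of $Y$ given $x$, so it is at most $V/2$. By convexity and Chebyshev's inequality, adding $\xi$ then raises $\mathbb EH$ by at least $\frac12-C\varepsilon^4(1+V)$. Hence

$$2\frac d{dt}\mathbb EH(D)\ge1-V-C\varepsilon^4(1+V).$$

As $0\le\mathbb EH(D)\le V=S'$, integration gives $2S'+(1+C\varepsilon^4)S\ge(1-C\varepsilon^4)(t-t_1)$. Therefore

$$S(t)\ge(1-C\varepsilon^4)(t-t_1)-2. \tag{5.10}$$

**Step 4. Conclusion.** By (5.4), $p^2\bar Y\le K$. So (5.9) gives $S\le KT$, and (5.7) gives $\int_{t_1}^{t_2}\mathbb P(\mathcal L)\,dt\le K$. Inserting (5.9) and (5.10) into (5.2), we obtain

$$L(t)\ge(1-C\varepsilon^4)\int_{t_1}^tp(s)^4(s-t_1)\,ds-K\ge\tfrac32t^2p^4-C\varepsilon^4T.$$

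Put $P_t:=pt^{1/4}\ge P_c+\varepsilon$. For $t\ge\varepsilon T$, it follows that

$$\log Z-p\,y_ct^{5/4}\ge t\big(\Lambda(P_t)-y_cP_t\big)-C\varepsilon^4T\ge c\varepsilon^3T.$$

Moreover, (5.9) gives $\bar Y\ge c\varepsilon^6\sqrt T$. Both conditions defining $t_2$ thus hold strictly, so $t_2=T$.

This proves the lower bound for $P\ge P_c+\varepsilon$. It extends to $P\ge P_c$ by the convexity of $\log Z$ in $p$, applied at the points $P$, $P+\varepsilon$ and $P+2\varepsilon$. ∎

## 6 Localisation of the traits

In this section, $P$ ranges in a compact subset of $(0,\infty)$. We set $p:=PT^{-1/4}$, which no longer depends on $t$, and $\theta_P:=3P^2\sqrt T$.

**Proposition 6.1.** *Let $\varepsilon:=T^{-c_1}$, where $c_1>0$ is any sufficiently small number. For large $T$,*

$$\iint_{|\theta-\theta_P|\ge\varepsilon\sqrt T}e^{px}f(T)\le\exp\big(T\Lambda(P)-\varepsilon^6T\big), \tag{6.1}$$

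*and, for every $x$,*

$$\int_{|\theta-\theta_P|\ge3\varepsilon\sqrt T}\theta^2f(T,x,\theta)\,d\theta\le\exp\big(T\Lambda(P)-px-\tfrac12\varepsilon^6T\big)+\text{negligible}. \tag{6.2}$$

*Proof.*

**Step 1. Large traits.** Let $\varepsilon\le\eta\le\eta_0$, with $\eta_0$ a small constant. The upper bound of Proposition 5.1, used at $P\pm c\eta$, gives

$$\int_{|xT^{-5/4}-6P^3|\ge\eta}e^{px}\rho(T)\le\exp\big(T\Lambda(P)-c\eta^2T\big). \tag{6.3}$$

Take $r:=\eta\sqrt T/8$. Where $b_r\le\theta_P+7r$, the traits above $\theta_P+8r$ make up a fraction at most $e^{-r^2}$ of the population.

By Proposition 4.1, the points where $b_r>\theta_P+7r$ and $|xT^{-5/4}-6P^3|\le c'\eta$ contribute to $Z$ at most

$$\exp\Big(6P^4T+c'P\eta T+T+3r^2-\tfrac12(\theta_P+4r)^2+O_-(T)\Big)\le\exp\big(T\Lambda(P)-c\eta T\big),$$

provided $c'$ is small. The other points are treated as in (6.3). Thus

$$\iint_{\theta\ge\theta_P+\eta\sqrt T}e^{px}f(T)\le\exp\big(T\Lambda(P)-c\eta^2T\big). \tag{6.4}$$

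We shall also need, for $1\le r\le\sqrt T$,

$$\iint e^{px+r\theta}B[f(T)]\le e^{r^2/4}\int e^{px+rb_r}\rho\le\exp\big(T\Lambda(P)+Cr\sqrt T+O_-(T)\big). \tag{6.5}$$

The bound is clear on $\{b_r\le C_1\sqrt T\}$. On the complement, $rb_r\le\frac15(b_r-3r)^2-C_1^2T/10$ if $C_1$ is large. By the Cauchy-Schwarz inequality and Propositions 4.1 and 5.1, $\int\rho\,e^{px+(b_r-3r)_+^2/5}\le e^{CT}$. Taking $C_1$ large proves (6.5).

**Step 2. A functional that detects small traits.** Set

$$\Delta:=\varepsilon\sqrt T/5,\qquad q:=\varepsilon^2\sqrt T,\qquad t_0:=T-\varepsilon^4T.$$

By Proposition 5.1, for $t\in[t_0,T]$,

$$Z(t,p)\le\bar Z(t):=\exp\big(T\Lambda(P)-(1+p^2\theta_P)(T-t)+\varepsilon^7T\big).$$

Let $\mathcal K(s,t)$ be the evolution operator of $\partial_t=\theta\partial_{xx}-\rho$. We separate the individuals born before and after $t_0$:

$$f=f^o+f^y,\qquad f^o(t):=\mathcal K(t_0,t)f(t_0),\qquad f^y(t):=\int_{t_0}^t\mathcal K(s,t)B[f(s)]\,ds.$$

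The integral $\int e^{px}f^odx$ grows at rate at most $p^2\theta$. We use this for $p^2\theta\le p^2\theta_P+\frac12$. For larger traits we use $f^o\le f$ and (6.4) at time $t$, with a fixed $\eta$. We obtain

$$\iint e^{px}f^o(t)\le2\bar Z(t)\,e^{-(t-t_0)/2}. \tag{6.6}$$

The function $f^y$ is weakly differentiable in $\theta$ on all of $\Theta$. Define

$$\Phi(m):=\log\big(1+e^{q(\theta_P-3\Delta-m)}\big),\qquad\Psi[g]:=g\,\Phi\big(\theta+\min(g'/g,\Delta)\big),$$

$$F(t):=\iint e^{px}\,\Psi[f^y(t)].$$

The function $\Phi$ is convex and decreasing, with $|\Phi'|\le q\min(1,\Phi)$. So $\Psi[g]$ is convex and $1$-homogeneous in $(g,g')$, and nonincreasing in $g'$. Moreover,

$$\Psi[g]\le CT(g+|g'|),\qquad\Psi[g]\ge g\quad\text{for }\theta\le\theta_P-5\Delta. \tag{6.7}$$

**Step 3. Effect of movement and death.** With $\beta:=C\varepsilon^2$, we have

$$\Phi\big(m-1/(2\theta)\big)\le(1+\beta)\Phi(m)\qquad\text{for }m\le\theta+\Delta.$$

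For $\theta\ge\theta_P/4$, this follows from $|\Phi'|\le q\Phi$. For smaller $\theta$, it follows from $|\Phi'|\le q$ and $\Phi(m)\ge q\theta_P/2$.

Since $\partial_\theta\Gamma_{\theta\tau}\ge-\Gamma_{\theta\tau}/(2\theta)$, Jensen's inequality gives

$$\Psi[\Gamma_{\theta\tau}*g]\le(1+\beta)\,\Gamma_{\theta\tau}*\Psi[g].$$

Expand $e^{A(t-s)}\mathcal K(s,t)$ in its Duhamel series in the coefficient $A-\rho\in[0,A]$. The term of order $j$ contains $j+1$ heat kernels. Summing the series, we find

$$F(t)\le(1+\beta)\int_{t_0}^t\iint e^{px+(p^2\theta+A\beta)(t-s)}\,\Psi\big[B[f(s)]\big]\,dx\,d\theta\,ds. \tag{6.8}$$

**Step 4. Effect of births.** Write $B=B[f(s)]$ and $z=B'/B$. As in Lemma 4.3, $z=-2\langle\xi\rangle$. Jensen's inequality gives

$$\int Be^{z^2/8}\,d\theta\le\sqrt2\,\rho. \tag{6.9}$$

For $\theta\ge\theta_P-\Delta$, we have $\Psi[B]\le B\big(e^{-q\Delta}+CT(1+|z|)\mathbf 1_{|z|>\Delta}\big)$. Apply the Cauchy-Schwarz inequality, (6.9), and (6.5) at time $s$ with $r=2p^2\varepsilon^4T$. These traits then contribute to (6.8) at most

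$$\exp\big(T\Lambda(P)+C\varepsilon^4T-q\Delta\big)\le\bar Z(t)\,e^{-q\Delta/2}.$$

For the other traits, we claim that

$$\int\Psi[B]\,d\theta\le\int\Psi[f^y]\,d\theta+CT\int f^od\theta+CT\rho\,e^{-\Delta^2/8}. \tag{6.10}$$

By (6.9), replacing $\Psi[B]$ by $B\,\Phi(\theta+z)$ costs at most the last term. This new expression is still subadditive in $B$.

The births with at least one parent in $f^o$ form a mixture of translates of $G$, of mass at most $2\int f^o$. By (6.7), they give the second term.

Let $B^y$ denote the remaining births, and let $\langle\cdot\rangle$ be the average over their parents. Integration by parts gives $\langle(\partial_\theta\log f^y)(\theta_1)\rangle\le-\langle\xi\rangle$, the inequality coming from the boundary term at $\theta_{\min}$. By symmetry, $\langle\theta_1\rangle=\theta-\langle\xi\rangle$. Hence

$$\theta+\partial_\theta\log B^y=\theta-2\langle\xi\rangle\ge\big\langle\theta_1+(\partial_\theta\log f^y)(\theta_1)\big\rangle.$$

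Apply $\Phi$ and Jensen's inequality, multiply by $B^y$ and integrate in $\theta$. This gives the first term and proves (6.10).

**Step 5. Conclusion.** By (6.6), (6.8) and Step 4, the ratio $\phi:=F/\bar Z$ satisfies

$$\phi(t)\le(1+\beta)\int_{t_0}^te^{-(1+p^2\Delta-A\beta)(t-s)}\Big(\phi(s)+CTe^{-(s-t_0)/2}\Big)ds+e^{-q\Delta/2}.$$

Here $p^2\Delta=P^2\varepsilon/5$, whereas $A\beta=O(\varepsilon^2\log T)$. Grönwall's lemma gives $\phi(T)\le T^Ce^{-c\varepsilon^5T}$. Together with (6.4), (6.6) and (6.7), this proves (6.1).

Finally, an offspring with $|\theta-\theta_P|\ge3\varepsilon\sqrt T$ either has a parent with $|\theta_i-\theta_P|\ge2\varepsilon\sqrt T$, or has a deviation $|\xi|\ge\varepsilon\sqrt T$. So (6.2) follows from (3.4) and from (6.1) at the times in $[T-1,T]$. ∎

**Lemma 6.2.** *Let $\alpha<5/4$ and $y_1>y_c$. Uniformly for $y_c-T^{\alpha-5/4}\le y\le y_1$,*

$$\log\rho(T,yT^{5/4})=T\big(1-(y/y_c)^{4/3}\big)+O_-(T).$$

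*Proof.* The upper bound is (5.1) with $6P^3=y$.

For the lower bound, choose $P$ with $6P^3=\max(y,y_c)$. Let $\varepsilon=T^{-c_1}$, with $c_1<5/4-\alpha$ small, and $T':=(1-\varepsilon)T$. Apply Proposition 5.1, (6.1) and (6.3) at time $T'$. They show that the individuals with $|x-yT^{5/4}|\le C\varepsilon T^{5/4}$ and $c\sqrt T\le\theta\le C\sqrt T$ have mass at least

$$\exp\Big(T\big(1-(y/y_c)^{4/3}\big)-C\varepsilon T\Big).$$

Now $f(T)\ge e^{-A\varepsilon T}\,\Gamma_{\theta\varepsilon T}*f(T')$. Between these individuals and the point $yT^{5/4}$, this kernel is at least $e^{-C\varepsilon T\log T}$. ∎

## 7 Convergence to the wave (Theorem 2.2)

*Proof of Theorem 2.2.* Fix a small $c_1>0$, and set $\varepsilon:=T^{-c_1}$ and $L:=\varepsilon^8T$. We use the variables

$$t-T,\qquad\frac{x-y_cT^{5/4}}{(2T)^{1/4}},\qquad\frac\theta{\sqrt{2T}},$$

and call them $t,x,\theta$ again. We rescale $f$ and $B[f]$ as densities in the new trait, so that (1.1) keeps its form. Put

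$$k:=\sqrt{2/3},\qquad c_*:=k+1/k=5/\sqrt6,\qquad z:=x-c_*t.$$

Apply (5.1) and (6.2) at the times under consideration, with $p=P_cT^{-1/4}$, and apply Lemma 6.2. Linearising their exponents produces an error $O(L^2/T)$. If $c_1$ is small, we obtain, for $-L\le t\le0$,

$$\begin{aligned}
&\rho\le e^{-kz+\varepsilon L}+e^{-T}&&\text{for all }z,\\
&\rho\ge e^{-kz-\varepsilon L}&&\text{for }\varepsilon L\le z\le10L,\\
&\textstyle\int_{|\theta-1|>3\varepsilon}f\,d\theta\le e^{-20L}&&\text{for }z\ge-20L.
\end{aligned} \tag{7.1}$$

All the terms $o(\cdot)$ below refer to $T\to\infty$ and are uniform.

**Step 1. Freezing the distribution of the traits.** Let $I:=[1-4\varepsilon,1+4\varepsilon]$ and $\varrho:=\int_If\,d\theta$. Let $\mu(t,x,\cdot)$ be the probability density on $I$ proportional to $(A-\rho)f+B[f]$. For $\theta\in I$,

$$\partial_tf=\theta\partial_{xx}f-Af+\big(\phi(\varrho)+E\big)\mu,\qquad\phi(u):=(A+1-u)u,$$

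where $E:=\int_IB[f]-\varrho-(\rho-\varrho)\varrho$. We have $|E|\le A^2$ everywhere. By (7.1) and the Gaussian tail of $\xi$, we have $|E|\le e^{-15L}$ for $z\ge-20L$.

We now regard $\mu$ as given, and introduce two problems on $[-L,0]\times\mathbb R\times I$:

$$\begin{aligned}
\partial_tW&=\theta\partial_{xx}W-AW+(A+1)\,w\,\mu,& w&:=\textstyle\int_IW\,d\theta,\\
\partial_tV&=\theta\partial_{xx}V-AV+\phi(v)\,\mu,& v&:=\textstyle\int_IV\,d\theta.
\end{aligned}$$

At time $-L$, we take $W=f$ for $\varepsilon L\le z\le10L$ and $W=e^{-kz}\mu$ elsewhere. At the same time we take $V=W\mathbf 1_{z\ge\varepsilon L}$.

On $[0,A/2]$ we have $0\le\phi'\le A+1$. Both problems therefore obey a comparison principle, and $V\le W$. For $\theta\in I$,

$$(1-5\varepsilon)\Gamma_{(1-4\varepsilon)\tau}\le\Gamma_{\theta\tau}\le(1+5\varepsilon)\Gamma_{(1+4\varepsilon)\tau}.$$

Insert this into Duhamel's formula and integrate in $\theta$. Every nonnegative solution of the linear problem then satisfies

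$$e^{\tau-CA\varepsilon(1+\tau)}\,\Gamma_{(1-4\varepsilon)\tau}*w(s)\le w(s+\tau)\le e^{\tau+CA\varepsilon(1+\tau)}\,\Gamma_{(1+4\varepsilon)\tau}*w(s). \tag{7.2}$$

In the same way, after any time $s$, the function $v$ lies between the solutions of

$$\partial_tu=(1\pm4\varepsilon)\partial_{xx}u-Au+(1\pm5\varepsilon)\phi(u),\qquad u(s)=(1\pm5\varepsilon)v(s).$$

Note that $A\varepsilon\to0$. Comparison with solutions independent of $x$ shows that $v\le A/3$ throughout. It also gives $v\le2$ for $t\ge1-L$, and $v\le1+o(1)$ for $t\ge-L/2$.

Let $\mathcal S_\tau$ be the semiflow of (1.2). Since $\|\Gamma_{(1\pm4\varepsilon)\tau}-\Gamma_\tau\|_1\le C\varepsilon$, we also get

$$\|v(s+\tau)-\mathcal S_\tau v(s)\|_\infty=o(1)\qquad\text{for bounded }\tau\text{ and }s\ge1-L. \tag{7.3}$$

**Step 2. The function $v$ approximates $\rho$.** The difference $|f-V|$ is bounded by the solution of the linear problem with datum $|f-V|(-L)$ and source $|E|\mu$. We estimate this solution by (7.2), for $t\ge-L/2$ and $z\ge-L/100$. There are three contributions.

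- The datum on $\{z>10L\}$ and the source on $\{z\ge-20L\}$ are at most $e^{-8L}$. They are amplified by a factor at most $e^{2L}$.
- The source on $\{z<-20L\}$ lies at distance at least $19L$. Its contribution is at most $e^{-L}$.
- The datum on $\{z<\varepsilon L\}$ lies at distance at least $2.02\,\tau$, where $\tau=t+L\ge L/2$, because $c_*>2.041$. Its contribution is at most $A\exp\big((1-1.01^2+o(1))\tau\big)$.

Using (7.1) once more, we conclude that

$$\rho-v=o(1)\qquad\text{for }-L/2\le t\le0,\quad z\ge-L/100. \tag{7.4}$$

**Step 3. Descent to the unit scale.** Let $\mathcal C(\sigma,h)$ be the set of positive functions $u$ on $\mathbb R$ such that

$$\Big|\log\frac{u(x+y)}{u(x)}+ky\Big|\le\sigma|y|+h\qquad\text{for all }x,y.$$

By (7.1) and (7.2),

$$w=e^{-kz+O(A\varepsilon L)}\qquad\text{on }[-L,0]\times\mathbb R. \tag{7.5}$$

So $w(s)\in\mathcal C(0,CA\varepsilon L)$ at every time $s$. We now reduce the additive error, at a small cost in the slope.

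If $u\in\mathcal C(\sigma,h)$, then $\Gamma_\tau*u$ belongs to the same set. It also satisfies the classical inequality $(\log\Gamma_\tau*u)''\ge-1/(2\tau)$. Taylor's formula with $y=\pm2\sqrt{h\tau}$ then shows that

$$\Gamma_\tau*u\in\mathcal C\big(\sigma+\sqrt{h/\tau},\,0\big).$$

Suppose that $w(s)\in\mathcal C(\sigma,h)$ with $\sigma\le1\le h$, and take $\tau=\varepsilon^{-1/2}h$. The two convolutions in (7.2) differ by a further convolution with $\Gamma_{8\varepsilon\tau}$. Since the logarithmic slope is bounded, this changes the logarithm by $O(\varepsilon\tau+\sqrt{\varepsilon\tau})$. Hence

$$w(s+\varepsilon^{-1/2}h)\in\mathcal C\big(\sigma+2\varepsilon^{1/4},\ \varepsilon^{1/5}h\big).$$

Because $\varepsilon$ is a negative power of $T$, a bounded number of iterations brings $h$ below $1$. We then iterate once more with $h=1$. The total time needed is $O(A\varepsilon^{1/2}L)=o(L)$, and the starting time is arbitrary. Therefore

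$$w(t)\in\mathcal C(o(1),o(1))\qquad\text{for }-3L/4\le t\le0. \tag{7.6}$$

By (7.2), for such $t$ and for bounded $y$ and $\tau\ge0$,

$$w(t+\tau,x+y)=(1+o(1))\,e^{-k(y-c_*\tau)}\,w(t,x). \tag{7.7}$$

**Step 4. The competition is a lower-order term ahead of the front.** We claim that

$$0\le w-v\le Cw^{5/4}\qquad\text{for }t\ge-L/2. \tag{7.8}$$

The difference $W-V$ solves the linear problem with source $v^2\mu$. We have $v^2\le Aw^{5/4}$ throughout, and $v^2\le2w^{5/4}$ for $t\ge1-L$. Observe also that

$$1+(5k/4)^2-(5k/4)\,c_*=-1/24. \tag{7.9}$$

By (7.2), (7.5) and (7.9), we first obtain $w-v\le e^{o(L)}e^{-5kz/4}$. Thus

$$M(t):=\sup_x\frac{w-v}{w^{5/4}}\le e^{o(L)}.$$

For $t\ge-3L/4$, estimates (7.2), (7.6), (7.7) and (7.9) give $M(t+1)\le e^{-1/25}M(t)+C$. Iterating this proves (7.8).

**Step 5. Identification of the profile.** For $t\in[-L/4,0]$, choose $\zeta(t)$ such that $w(t,\zeta(t))=1$. By (7.5)–(7.7),

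$$\zeta(t)=c_*t+O(A\varepsilon L),\qquad\zeta(t)-\zeta(t-1)=c_*+o(1). \tag{7.10}$$

Take any sequences $T\to\infty$ and $t_T\in[-L/4,0]$, and move the origin to $(t_T,\zeta(t_T))$. By (7.3) and parabolic regularity, a subsequence of the functions $v$ converges locally uniformly to a bounded nonnegative solution $u$ of (1.2) on $(-\infty,0]\times\mathbb R$. By (7.7) and (7.8),

$$|u-e^{-kz}|\le Ce^{-5kz/4}.$$

The wave $U(z)=e^{-kz}(1+e^{-kz/2})^{-2}$ satisfies the same estimate. The function $|u-U|$ is a subsolution for $\partial_t-\partial_{xx}-1$. By (7.9), the bounded quantity $\sup_xe^{5kz/4}|u-U|$ is multiplied by at most $e^{-\tau/24}$ over any time interval of length $\tau$. Letting the initial time tend to $-\infty$ gives $u=U$.

We have proved that

$$v(t,\zeta(t)+y)=U(y)+o(1)\qquad\text{for bounded }y\text{ and }-L/4\le t\le0. \tag{7.11}$$

Since $v\le w$, property (7.6) makes this uniform on half-lines $y\ge-R$.

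**Step 6. Persistence behind the front.** Let $\eta>0$ be small and $R$ large. Consider a point $x\in[-L/100,\zeta(0)-R]$. By (7.10), there is a time $t_x\in[-L/4,-R/3]$ such that $|x-\zeta(t_x)|\le3$. By (7.11), $v(t_x,\cdot)\ge m:=U(5)$ on $[x-1,x+1]$.

The hair-trigger effect provides $\tau_0$ such that

$$\mathcal S_\tau(m\mathbf 1_{[-1,1]})\ge1-\eta\quad\text{on }[-1,1],\qquad\text{for all }\tau\ge\tau_0.$$

Take $R\ge3\tau_0$, and divide $[t_x,0]$ into intervals whose lengths lie in $[\tau_0,2\tau_0]$. By (7.3) and induction, $v\ge1-2\eta\ge m$ on $[x-1,x+1]$ at the end of each interval. So $1-2\eta\le v(0,x)\le1+o(1)$.

Together with (7.4) and Step 5, this yields

$$\sup_{x\ge-L/100}\big|\rho(0,x)-U(x-\zeta(0))\big|=o(1).$$

Return to the original variables, and set

$$X(T):=y_cT^{5/4}+(2T)^{1/4}\zeta(0),\qquad\alpha:=\tfrac54-\tfrac{17}2c_1.$$

Then $T^\alpha=\varepsilon^{1/2}LT^{1/4}$, and $A\varepsilon L\ll\varepsilon^{1/2}L\ll L$. This proves the first assertion. For general $\lambda$, the unit of length $(2T)^{1/4}$ becomes $\sqrt{2\lambda}\,T^{1/4}$, which gives the factor $\sqrt{12\lambda}$.

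Finally, compare the first assertion at time $T-1$ with (7.4) and (7.11) at $t=-1$. Since $U$ is strictly decreasing, (7.10) gives

$$X(T)-X(T-1)\sim c_*(2T)^{1/4}=\tfrac54y_cT^{1/4}.\qquad∎$$

## 8 Traits carried by the front (Theorem 2.3)

*Proof of Theorem 2.3.* The estimate on $\log\rho$ is Lemma 6.2.

Given $x=yT^{5/4}$, choose $P$ with $6P^3=y$. Then $\theta_P=\bar\theta(T,x)$, and Lemma 6.2 reads $\log\rho=T\Lambda(P)-px+O_-(T)$. Choose $c_1$ so small that this error is $o(\varepsilon^6T)$, where $\varepsilon=T^{-c_1}$.

By (6.2), the traits with $|\theta-\bar\theta|\ge3\varepsilon\sqrt T$ contribute at most $e^{-\varepsilon^6T/4}$ to $\int(\theta/\bar\theta-1)^2f/\rho\,d\theta$. The other traits contribute $O(\varepsilon^2)$. ∎

## References

[1] M. J. Ablowitz and A. Zeppetella. Explicit solutions of Fisher's equation for a special wave speed. *Bull. Math. Biol.* 41 (1979), 835–840.

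[2] D. G. Aronson and H. F. Weinberger. Nonlinear diffusion in population genetics, combustion, and nerve pulse propagation. *Lecture Notes in Math.* 446, Springer (1975), 5–49.

[3] N. H. Barton, A. M. Etheridge and A. Véber. The infinitesimal model: definition, derivation, and implications. *Theor. Popul. Biol.* 118 (2017), 50–73.

[4] N. Berestycki, C. Mouhot and G. Raoul. Existence of self-accelerating fronts for a non-local reaction-diffusion equations. arXiv:1512.00903.

[5] E. Bouin, V. Calvez, N. Meunier, S. Mirrahimi, B. Perthame, G. Raoul and R. Voituriez. Invasion fronts with variable motility: phenotype selection, spatial sorting and wave acceleration. *C. R. Math.* 350 (2012), 761–766.

[6] E. Bouin, C. Henderson and L. Ryzhik. The Bramson logarithmic delay in the cane toads equations. *Quart. Appl. Math.* 75 (2017), 599–634.

[7] E. Bouin, C. Henderson and L. Ryzhik. Super-linear spreading in local and non-local cane toads equations. *J. Math. Pures Appl.* 108 (2017), 724–750.

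[8] N. Boutillon and L. Rossi. Reaction-diffusion model for a population structured in phenotype and space. I – Criterion for persistence. arXiv preprint (2024).

[9] V. Calvez, J. Crevat, L. Dekens, B. Fabrèges, F. Kuczma, F. Lavigne and G. Raoul. Influence of the mode of reproduction on dispersal evolution during species invasion. *ESAIM Proc. Surveys* 67 (2020), 120–134.

[10] V. Calvez, C. Henderson, S. Mirrahimi and O. Turanova, with a numerical appendix by T. Dumont. Non-local competition slows down front acceleration during dispersal evolution. *Ann. H. Lebesgue* 5 (2022); arXiv:1810.07634.

[11] V. Calvez, D. Poyato and F. Santambrogio. Uniform contractivity of the Fisher infinitesimal model with strongly convex selection. *Anal. PDE* 18 (2025), 1835–1874.

[12] L. Dekens and F. Lavigne. Front propagation of a sexual population with evolution of dispersion: a formal analysis. *SIAM J. Appl. Math.* 81 (2021); arXiv:2105.02523.

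[13] G. Pisier. Probabilistic methods in the geometry of Banach spaces. *Lecture Notes in Math.* 1206, Springer (1986), 167–241.

[14] G. Raoul. Macroscopic limit from a structured population model to the Kirkpatrick-Barton model. *Bull. Sci. Math.* 205 (2025), 103697.

[15] K. Uchiyama. The behavior of solutions of some non-linear diffusion equations for large time. *J. Math. Kyoto Univ.* 18 (1978), 453–508.
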